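\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\set}[2]{\{#1 \mid #2\}}
\newcommand{\seq}[2]{\langle #1 \mid #2\rangle}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
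\newcommand{\cX}{\mathcal{X}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\ZFC}{\mathsf{ZFC}}

\begin{document}

\title{A dense ideal on $\omega_2$ implies the Continuum Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\CH$ follows from the existence of an $\omega_2$-complete $\omega_2$-dense ideal on $\omega_2$, with no further assumption on the quotient algebra. More generally, if $\mu^+$ carries a dense ideal, then $\mu^{<\mu}=\mu$. Thus dense ideals on all double successors imply $\GCH$, and no successor cardinal has both a dense ideal and the tree property. The proof also shows that every saturated ideal on $\omega_2$ has density at least $\min\{2^{\aleph_0},\aleph_\omega\}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Ideals with small quotients allow accessible cardinals to behave like large cardinals in a generic extension. One reason for studying them is that, unlike ordinary large cardinals, they can decide values of the continuum function; this is a central theme of Foreman's survey \cite{F}. In this paper we ask what the size of the quotient alone says about cardinal arithmetic below the cardinal which carries the ideal.

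Recall that a $\kappa$-complete ideal $I$ on $\kappa$ is \emph{dense} if the algebra $\mathcal P(\kappa)/I$ has a dense subset of size $\kappa$. By Ulam's theorem, this is the least possible size when $\kappa$ is a successor. Woodin proved the consistency of a dense ideal on $\omega_1$ from large cardinals (see \cite{F,W}). A construction for the successors of other regular cardinals is given by Eskew \cite{E}. Eskew and Hayut \cite{EH} obtained dense ideals on all these cardinals at once, and Mohammadpour and Sargsyan \cite{MS} have recently constructed dense ideals by forcing over determinacy models.

Several theorems derive $\CH$ from an ideal on $\omega_2$. The simplest applies to $\omega_2$-complete ideals whose quotient adds no reals, for instance because it is equivalent to $\Col(\omega_1,\omega_2)$. Cox and Eskew \cite{CE} showed that a presaturated ideal with a semiproper quotient suffices. Woodin derived $\CH$ from a uniform countably complete ideal on $\omega_2$ whose quotient has a dense subset of size $\omega_1$ (see \cite{F}, and \cite{E} for higher versions). So these results either restrict the forcing properties of the quotient, or require its density to be smaller than the underlying cardinal. They leave open whether a dense ideal on $\omega_2$ implies $\CH$, and we know of no earlier answer. The analogy with $\omega_1$ gives little guidance: a dense ideal on $\omega_1$ is consistent with both $\CH$ and its negation \cite{F,W}.

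We prove in $\ZFC$ that the answer is positive, and that the corresponding statement holds at every successor cardinal:
\begin{equation}\label{eq:main}
\mbox{if $\mu^+$ carries a dense ideal, then $\mu^{<\mu}=\mu$.}
\end{equation}

This has consequences for compactness. Cox and Eskew \cite{CE} studied whether the tree property at $\omega_2$ can be combined with a saturated ideal on $\omega_2$, and proved that it cannot if $2^{\aleph_0}\le\aleph_2$. By (\ref{eq:main}), for dense ideals the combination is impossible without any arithmetic hypothesis.

Our proof shows that every $\mu^+$-sequence of subsets of a cardinal $\nu<\mu$ has many terms which can be computed from the earlier terms by one of $\mu^+$ fixed rules. If $2^\nu>\mu$, one can diagonalize against the rules. The rules are obtained by the shrinking argument which Shelah used to prove club guessing \cite[Chapter III]{S}. The closest precedent for our lower bounds on density is the work of Gitik and Shelah \cite{GS1,GS2}, who bounded from below the size of quotients which are Cohen or measure algebras.

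Section \ref{sec:prelim} collects the facts on saturated ideals that we need, and Section \ref{sec:review} recalls two standard arguments which deal with special cases. We prove (\ref{eq:main}) and its consequences in Section \ref{sec:dense}. Section \ref{sec:sat} extends the argument to saturated ideals of larger density, and Section \ref{sec:open} lists some problems that remain.

\section{Preliminaries}\label{sec:prelim}

Throughout, an \emph{ideal on $\kappa$}, for a regular uncountable $\kappa$, is a proper $\kappa$-complete ideal which contains all singletons. We do not assume normality.

\subsection{Dense and saturated ideals}

For an ideal $I$ on $\kappa$, we write $I^*$ for the dual filter and $I^+$ for the family of \emph{positive} sets, i.e.\ the subsets of $\kappa$ not in $I$. Positive sets are unbounded in $\kappa$. We write $A\sub_I B$ if $A\setminus B\in I$, and $\PP_I$ for the forcing $(I^+,\sub_I)$.

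\begin{definition}
Let $I$ be an ideal on $\kappa$.
\begin{enumerate}
\item $I$ is \emph{$\theta$-dense} if there is a sequence $\seq{E_t}{t<\theta}$ of positive sets such that for every $A\in I^+$ there is $t$ with $E_t\sub_I A$. The least such cardinal $\theta$ is the \emph{density} of $I$.
\item $I$ is \emph{dense} if it is $\kappa$-dense.
\item $I$ is \emph{saturated} if $\PP_I$ is $\kappa^+$-cc.
\end{enumerate}
\end{definition}

Every dense ideal is saturated.

\subsection{Generic ultrapowers}

The following goes back to Solovay; see \cite[Chapter 22]{J}.

\begin{fact}\label{f:ult}
Let $I$ be an ideal on $\kappa$ and let $G$ be $\PP_I$-generic over $V$.
\begin{enumerate}
\item $G$ is an ultrafilter on $\mathcal P(\kappa)^V$. If $\seq{A_i}{i<\nu}\in V$ is a sequence of members of $G$ and $\nu<\kappa$, then $\bigcap_{i<\nu}A_i\in G$.
\item If $I$ is saturated, the ultrapower by $G$ gives an elementary embedding $j:V\to M$ with critical point $\kappa$, where $M$ is transitive and closed under $\kappa$-sequences from $V[G]$.
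\end{enumerate}
\end{fact}

We also need a lemma of Shelah; see \cite[Chapter 23]{J}.

\begin{fact}\label{f:cof}
If $\kappa$ is regular in $V$ and $(\kappa^+)^V$ is a cardinal in a generic extension $V[G]$, then $\cf(\kappa)=\cf(|\kappa|)$ holds in $V[G]$.
\end{fact}

\begin{lemma}\label{lm:cof}
Let $I$ be a saturated ideal on $\kappa=\mu^+$ and let $G$ be $\PP_I$-generic. Then in $V[G]$, $\mu$ is a cardinal, both $\mu$ and $\kappa$ have cofinality $\cf^V(\mu)$, and all regular cardinals of $V$ above $\kappa$ are regular.
\end{lemma}

\begin{proof}
The last assertion follows from the $\kappa^+$-cc. Since $j$ fixes all ordinals up to and including $\mu$, in $M$ the ordinal $\mu$ is a cardinal of cofinality $\cf^V(\mu)$ whose successor is $j(\kappa)>\kappa$. By the closure of $M$, in $V[G]$ too $\mu$ is a cardinal of this cofinality and $|\kappa|=\mu$. Now apply Fact \ref{f:cof}.
\end{proof}

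\subsection{Covering families}

The usual construction of a small cofinal subset of $[\mu^{+n}]^{<\mu}$ gives a family which stays cofinal in the extensions that concern us.

\begin{lemma}\label{lm:cover}
Let $\mu$ be regular and $\theta=\mu^{+n}$ for some $n<\omega$. There is $\cA\sub[\theta]^{<\mu}$ of size at most $\theta$ with the following property. Suppose $W$ is $V$ or a generic extension of $V$, and each $(\mu^{+k})^V$, $k\le n$, has cofinality at least $\mu$ in $W$. Then for every $\nu<\mu$ and every $f:\nu\to\theta$ in $W$ there is $a\in\cA$ with $\ran(f)\sub a$.
\end{lemma}

\begin{proof}
We define $\cA_n$ in $V$ by induction on $n$. Let $\cA_0$ be the set of ordinals below $\mu$. Given $\cA_n$, fix surjections $e_\gamma:\mu^{+n}\to\gamma$ for $0<\gamma<\mu^{+n+1}$, and let $\cA_{n+1}$ consist of all sets $e_\gamma[a]$ with $a\in\cA_n$.

Suppose $f:\nu\to(\mu^{+n+1})^V$ is in $W$. Its range is included in some such $\gamma$, so $f=e_\gamma\circ f'$ for some $f':\nu\to(\mu^{+n})^V$ in $W$. If $a\in\cA_n$ includes $\ran(f')$, then $e_\gamma[a]$ includes $\ran(f)$.
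\end{proof}

\section{A review of two standard arguments}\label{sec:review}

We claim no originality for the arguments in this section. The first explains why $\CH$ holds when the quotient is $\Col(\omega_1,\omega_2)$.

\begin{lemma}\label{lm:dist}
Let $I$ be an ideal on $\kappa$ and $\nu<\kappa$. If $\PP_I$ adds no subsets of $\nu$, then $2^\nu<\kappa$.
\end{lemma}

\begin{proof}
Suppose $\seq{y_\alpha}{\alpha<\kappa}$ is an injective sequence in ${}^\nu2$, and let $G$ be generic. For $i<\nu$, let $z(i)$ be the value for which $\set{\alpha}{y_\alpha(i)=z(i)}\in G$. Since $z\in V$, Fact \ref{f:ult}(i) gives $\set{\alpha}{y_\alpha=z}\in G$. But this set has at most one element.
\end{proof}

A forcing of size $\omega_2$ which collapses $\omega_2$ and preserves $\omega_1$ may well add reals, so Lemma \ref{lm:dist} does not apply directly to an arbitrary dense ideal on $\omega_2$. We will obtain the distributivity of the quotient only after the arithmetic is known (Corollary \ref{cor:dist}).

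The second argument removes singular $\mu$ from consideration.

\begin{lemma}\label{lm:reg}
If $\kappa=\mu^+$ carries a dense ideal, then $\mu$ is regular.
\end{lemma}

\begin{proof}
Let $\seq{E_t}{t<\kappa}$ witness density. By Lemma \ref{lm:cof}, there is a name $\dot f$ for a cofinal function from $\cf(\mu)$ to $\kappa$. For $t<\kappa$, let $R_t$ be the set of all $\beta$ such that some extension of $E_t$ forces $\beta\in\ran(\dot f)$. Each $R_t$ is unbounded in $\kappa$. By a recursion of length $\kappa$, choose pairwise distinct ordinals $\beta_{t,\gamma}\in R_t$ for $t,\gamma<\kappa$. Let $h:\kappa\to\kappa$ satisfy $h(\beta_{t,\gamma})=\gamma$.

For each $\gamma$, the conditions forcing $\gamma\in\ran(h\circ\dot f)$ are dense. So it is forced that $\cf(\mu)$ maps onto $\kappa$. Since $\mu$ remains a cardinal, $\cf(\mu)=\mu$.
\end{proof}

\section{Dense ideals}\label{sec:dense}

We now turn to the main result.

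\begin{theorem}\label{th:main}
Let $\mu$ be an infinite cardinal. If there is a dense ideal on $\mu^+$, then $\mu^{<\mu}=\mu$. In particular, if there is a dense ideal on $\omega_2$, then $\CH$ holds.
\end{theorem}

By Lemma \ref{lm:reg} we may assume that $\mu$ is regular, and there is nothing to prove if $\mu=\omega$. We will reuse the next two lemmas in Section \ref{sec:sat}, so we prove them in the following more general setting:
\begin{itemize}
\item $\mu$ is regular and uncountable, $\nu<\mu$ is an infinite cardinal, and $\kappa=\mu^+$;
\item $\theta$ is a cardinal with $\kappa\le\theta<\mu^{+\omega}$;
\item $I$ is a saturated ideal on $\kappa$, and $\seq{E_t}{t<\theta}$ witnesses that $I$ is $\theta$-dense;
\item $\cA\sub[\theta]^{<\mu}$ is given by Lemma \ref{lm:cover}.
\end{itemize}
By Lemma \ref{lm:cof}, the covering property of $\cA$ holds both in $V$ and in every extension by $\PP_I$.

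\subsection{Guessing samples}

\begin{definition}
A \emph{sample} is a function $x$ such that $\dom(x)\in\cA$ and $x(u)\in E_u$ for every $u\in\dom(x)$.
\end{definition}

We have no bound yet on the number of all samples. The first step is to find $\theta$ of them which suffice to avoid any given set in $I$.

\begin{lemma}\label{lm:guess}
There is a set $\cX$ of at most $\theta$ samples such that for all $b\in\cA$ and $S\in I^*$, some $x\in\cX$ satisfies $\dom(x)=b$ and $\ran(x)\sub S$.
\end{lemma}

\begin{proof}
Since $|\cA|\le\theta$, it is enough to deal with a single $b\in\cA$. Let us say that a set is \emph{full} if it meets $E_u$ for every $u\in b$.

\begin{claim}\label{cl:T}
There is $T\in I^*$ such that for every $S\in I^*$ there is $c\in\cA$ for which $c\cap T$ is full and included in $S$.
\end{claim}

\begin{proof}
Suppose not. We define a $\sub$-decreasing sequence $\seq{T_\xi}{\xi\le\mu}$ in $I^*$. Let $T_0=\kappa$. Given $T_\xi$, choose $S_\xi\in I^*$ such that
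\begin{equation}\label{eq:bad}
\mbox{there is no $c\in\cA$ for which $c\cap T_\xi$ is full and included in $S_\xi$,}
\end{equation}
and let $T_{\xi+1}=T_\xi\cap S_\xi$. At limit stages, including $\mu$, take intersections. These are in $I^*$ because $I$ is $\mu^+$-complete.

Each $E_u$ is positive, so we can choose a point of $E_u\cap T_\mu$ for every $u\in b$. Since $|b|<\mu$ and $\kappa\le\theta$, some $c\in\cA$ contains all these points. Thus $c\cap T_\xi$ is full for every $\xi\le\mu$.

The sets $c\cap(T_\xi\setminus T_{\xi+1})$, $\xi<\mu$, are pairwise disjoint and $|c|<\mu$, so one of them is empty. For this $\xi$ we have $c\cap T_\xi\sub T_{\xi+1}\sub S_\xi$, contrary to (\ref{eq:bad}).
\end{proof}

Fix $T$ as in Claim \ref{cl:T}. For each $c\in\cA$ such that $c\cap T$ is full, choose one sample with domain $b$ and range included in $c\cap T$. These samples are as required.
\end{proof}

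Fix such a set $\cX$ from now on.

\subsection{Predicting a sequence}

Suppose we are given a sequence of elements of ${}^\nu2$ up to stage $\alpha$ and wish to predict its next term. We use the earlier term with index $x(u)$ as evidence of how the sequence behaves on $E_u$.

\begin{definition}\label{def:Phi}
Let $\alpha<\kappa$, and let $\bar y=\seq{y_\beta}{\beta<\alpha}$ be a sequence in ${}^\nu2$. Suppose $a\in\cA$, $x\in\cX$ and $\ran(x)\sub\alpha$. We define $\Phi_{a,x}(\bar y)\in{}^\nu2$ by setting $\Phi_{a,x}(\bar y)(i)=1$ if and only if there is $t\in a$ such that
\begin{equation}\label{eq:Phi}
\alpha\in E_t\ \mbox{ and }\ y_{x(u)}(i)=1\mbox{ for all $u\in\dom(x)$ with $E_u\sub_I E_t$.}
\end{equation}
If $\ran(x)\not\sub\alpha$, then $\Phi_{a,x}(\bar y)$ is the constant function $0$.
\end{definition}

\begin{lemma}\label{lm:predict}
For every sequence $\bar y=\seq{y_\alpha}{\alpha<\kappa}$ in ${}^\nu2$ there are $a\in\cA$ and $x\in\cX$ such that
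\[
\set{\alpha<\kappa}{y_\alpha=\Phi_{a,x}(\bar y\rest\alpha)}\in I^+.
\]
\end{lemma}

\begin{proof}
For $i<\nu$ and $\varepsilon<2$, let
\[
Y_i^\varepsilon=\set{\alpha<\kappa}{y_\alpha(i)=\varepsilon},\qquad
D_i=\set{t<\theta}{E_t\sub_I Y_i^0\mbox{ or }E_t\sub_I Y_i^1}.
\]

\begin{claim}\label{cl:a}
There is $a\in\cA$ such that the set
\[
A=\bigcap_{i<\nu}\ \bigcup_{t\in a\cap D_i}E_t
\]
is positive.
\end{claim}

\begin{proof}
Let $G$ be $\PP_I$-generic. For each $i$, the family $\set{E_t}{t\in D_i}$ is dense in $\PP_I$. So in $V[G]$ there is $f:\nu\to\theta$ with $f(i)\in D_i$ and $E_{f(i)}\in G$ for all $i$. Choose $a\in\cA$ which includes $\ran(f)$. The sequence of the sets $\bigcup_{t\in a\cap D_i}E_t$, $i<\nu$, lies in $V$, and all its terms are in $G$. By Fact \ref{f:ult}(i), their intersection is in $G$, and hence it is positive.
\end{proof}

We work in $V$ again, and fix $a$ and $A$ as in Claim \ref{cl:a}. Whenever $t\in a$, $i<\nu$ and $E_t\cap Y_i^0$ is positive, choose $u(t,i)<\theta$ with
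\begin{equation}\label{eq:u}
E_{u(t,i)}\sub_I E_t\cap Y_i^0.
\end{equation}
We have chosen fewer than $\mu$ ordinals, so some $b\in\cA$ contains them all.

Consider the sets $E_t\cap Y_i^\varepsilon$ for $t\in a\cup b$, $i<\nu$ and $\varepsilon<2$. Remove from $\kappa$ all those which belong to $I$, and call the remainder $S$. Since fewer than $\mu$ sets were removed, $S\in I^*$. For all $t\in a\cup b$, $i<\nu$ and $\varepsilon<2$ we have:
\begin{equation}\label{eq:S}
\mbox{if $\beta\in S\cap E_t$ and $y_\beta(i)=\varepsilon$, then $E_t\cap Y_i^\varepsilon$ is positive.}
\end{equation}

By Lemma \ref{lm:guess}, there is $x\in\cX$ with domain $b$ and range included in $S$. The range of $x$ is bounded in $\kappa$, so the ordinals $\alpha\in A\cap S$ with $\ran(x)\sub\alpha$ form a positive set. Fix such an $\alpha$ and let $z=\Phi_{a,x}(\bar y\rest\alpha)$. We show that $z(i)=y_\alpha(i)$ for every $i<\nu$.

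Suppose first that $y_\alpha(i)=1$. Since $\alpha\in A$, there is $t\in a\cap D_i$ with $\alpha\in E_t$. By (\ref{eq:S}), $E_t\cap Y_i^1$ is positive, and since $t\in D_i$, this means $E_t\sub_I Y_i^1$. Now let $u\in b$ satisfy $E_u\sub_I E_t$. Then $E_u\cap Y_i^0\in I$. As $x(u)\in S\cap E_u$, (\ref{eq:S}) gives $y_{x(u)}(i)=1$. So $t$ satisfies (\ref{eq:Phi}), and $z(i)=1$.

Suppose next that $y_\alpha(i)=0$, and let $t$ be any element of $a$ with $\alpha\in E_t$. By (\ref{eq:S}), $E_t\cap Y_i^0$ is positive, so $u=u(t,i)$ is defined and belongs to $b$. By (\ref{eq:u}), $E_u\sub_I E_t$ and $E_u\cap Y_i^1\in I$. As $x(u)\in S\cap E_u$, (\ref{eq:S}) gives $y_{x(u)}(i)=0$. So no $t\in a$ satisfies (\ref{eq:Phi}), and $z(i)=0$.
\end{proof}

\subsection{Diagonalization}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $I$ be a dense ideal on $\kappa=\mu^+$, where $\mu$ is regular and uncountable. Suppose that $2^\nu\ge\kappa$ for some infinite $\nu<\mu$. We apply the preceding lemmas with $\theta=\kappa$, and enumerate $\cA\times\cX$ as $\seq{(a_\eta,x_\eta)}{\eta<\kappa}$.

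Define $\bar y=\seq{y_\alpha}{\alpha<\kappa}$ by recursion so that
\[
y_\alpha\in{}^\nu2\setminus\set{\Phi_{a_\eta,x_\eta}(\bar y\rest\alpha)}{\eta<\alpha}.
\]
This is possible because $|\alpha|\le\mu<2^\nu$. For every $\eta<\kappa$, the equality $y_\alpha=\Phi_{a_\eta,x_\eta}(\bar y\rest\alpha)$ can hold only for $\alpha\le\eta$. This contradicts Lemma \ref{lm:predict}, since positive sets are unbounded.

Hence $2^\nu\le\mu$ for all $\nu<\mu$. As $\mu$ is regular, $\mu^{<\mu}=2^{<\mu}=\mu$.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:gch}
Let $\nu$ and $\mu$ be infinite cardinals.
\begin{enumerate}
\item If $\nu^{++}$ carries a dense ideal, then $2^\nu=\nu^+$. So if every double successor carries a dense ideal, then $\GCH$ holds.
\item If $\mu^+$ carries a dense ideal, then there is a special $\mu^+$-Aronszajn tree. In particular, the tree property fails at $\mu^+$.
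\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply Theorem \ref{th:main} to $\mu=\nu^+$. For (ii), use Specker's theorem \cite{Sp} that $\mu^{<\mu}=\mu$ yields a special $\mu^+$-Aronszajn tree.
\end{proof}

We can now return to the hypothesis of Lemma \ref{lm:dist}. Every dense quotient at $\mu^+$ turns out to be as distributive as $\Col(\mu,\mu^+)$.

\begin{corollary}\label{cor:dist}
If $I$ is a dense ideal on $\kappa=\mu^+$, then $\PP_I$ adds no sequences of ordinals of length less than $\mu$. In particular, forcing with a dense ideal on $\omega_2$ adds no reals.
\end{corollary}

\begin{proof}
We may assume $\mu>\omega$, and use the notation above with $\theta=\kappa$. Let $\dot f$ name a function from some $\nu<\mu$ to the ordinals, and let $G$ be generic. By density and the covering property of $\cA$, there is $a\in\cA$ such that each value $\dot f(i)$ is decided by some $E_t$ with $t$ in
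\[
G_a=\set{t\in a}{E_t\in G}.
\]
By Theorem \ref{th:main}, the function $\alpha\mapsto\set{t\in a}{\alpha\in E_t}$ takes at most $2^{|a|}\le\mu$ values. By Fact \ref{f:ult}(i), it is constant on a set in $G$, and its value there must be $G_a$. So $G_a\in V$, and therefore $\dot f^G\in V$.
\end{proof}

\section{Saturated ideals}\label{sec:sat}

The equality $\theta=\kappa$ was not needed for Lemmas \ref{lm:guess} and \ref{lm:predict}. They therefore give a lower bound on the density of an arbitrary saturated ideal.

\begin{theorem}\label{th:sat}
Let $\mu$ be regular. Every saturated ideal on $\mu^+$ has density at least $\min\{\mu^{<\mu},\mu^{+\omega}\}$. In particular, if $2\le n<\omega$ and there is a saturated $\omega_n$-dense ideal on $\omega_2$, then $2^{\aleph_0}\le\aleph_n$.
\end{theorem}

\begin{proof}
Let $\theta$ be the density of the ideal. By Lemma \ref{lm:cof} the quotient changes the cofinality of $\kappa=\mu^+$, so $\theta\ge\kappa$. We may thus assume that $\mu>\omega$ and $\theta<\mu^{+\omega}$, which is the setting of Section \ref{sec:dense}.

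Suppose $2^\nu>\theta$ for some infinite $\nu<\mu$. Since $|\cA\times\cX|\le\theta$, we can choose $y_\alpha\in{}^\nu2$ by recursion on $\alpha<\kappa$ so that $y_\alpha\ne\Phi_{a,x}(\bar y\rest\alpha)$ for all $a\in\cA$ and $x\in\cX$. This contradicts Lemma \ref{lm:predict}. Hence $\mu^{<\mu}=2^{<\mu}\le\theta$.
\end{proof}

\begin{remark}
For $n=2$, Theorem \ref{th:main} improves the bound from $\aleph_2$ to $\aleph_1$. No such improvement is possible for $n\ge3$, granted the consistency of $\GCH$ with a normal dense ideal $I$ on $\omega_2$ (see \cite{E}). Force over such a model with $\Add(\omega,\omega_n)$, and let $\bar I$ be the ideal generated by $I$. By the duality theorem (see \cite{F}), $\Add(\omega,\omega_n)*\dot{\PP}_{\bar I}$ is equivalent to $\PP_I*\Add(\omega,j(\omega_n))$. The latter forcing is $\omega_3$-cc, and by $\GCH$ it has a dense subset of size $\omega_n$. So in the extension, $\bar I$ is saturated and $\omega_n$-dense, and $2^{\aleph_0}=\aleph_n$.
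\end{remark}

\section{Open questions}\label{sec:open}

Theorem \ref{th:main} gives no information about $2^\mu$. To predict subsets of $\mu$ we would need samples of size at least $\mu$, and the counting in Claim \ref{cl:T} does not work for these.

\begin{question}
Does the existence of an arbitrary dense ideal on $\mu^+$ imply $2^\mu\le\mu^{++}$?
\end{question}

The cardinal $\mu^{+\omega}$ enters Theorem \ref{th:sat} only through the covering family of Lemma \ref{lm:cover}.

\begin{question}
Must every saturated ideal on $\omega_2$ have density at least $2^{\aleph_0}$?
\end{question}

By Corollary \ref{cor:dist}, the quotient of a dense ideal on $\omega_2$ collapses $\omega_2$ without adding countable sequences. We do not know how far this is from a complete description.

\begin{question}
Which forcings of size $\omega_2$ can consistently be equivalent to $\PP_I$ for an ideal $I$ on $\omega_2$?
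\end{question}

\begin{thebibliography}{99}

\bibitem{CE} S.~Cox and M.~Eskew, \emph{Compactness versus hugeness at successor cardinals}, J. Math. Log. \textbf{23} (2023).

\bibitem{E} M.~Eskew, \emph{Dense ideals and cardinal arithmetic}, J. Symb. Log. \textbf{81} (2016), 789--813; arXiv:1901.01160.

\bibitem{EH} M.~Eskew and Y.~Hayut, \emph{Dense ideals}, arXiv:2410.14359.

\bibitem{F} M.~Foreman, \emph{Ideals and generic elementary embeddings}, in: Handbook of Set Theory, Springer, 2010, 885--1147.

\bibitem{GS1} M.~Gitik and S.~Shelah, \emph{Forcings with ideals and simple forcing notions}, Israel J. Math. \textbf{68} (1989), 129--160.

\bibitem{GS2} M.~Gitik and S.~Shelah, \emph{More on simple forcing notions and forcings with ideals}, Ann. Pure Appl. Logic \textbf{59} (1993), 219--238.

\bibitem{J} T.~Jech, \emph{Set Theory}, third millennium edition, Springer, 2003.

\bibitem{MS} R.~Mohammadpour and G.~Sargsyan, \emph{Dense ideals in forcing extensions of Nairian models}, arXiv:2611.28226.

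\bibitem{S} S.~Shelah, \emph{Cardinal Arithmetic}, Oxford Logic Guides 29, Oxford University Press, 1994.

\bibitem{Sp} E.~Specker, \emph{Sur un probl\`eme de Sikorski}, Colloq. Math. \textbf{2} (1949), 9--12.

\bibitem{W} W.~H.~Woodin, \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}, second edition, de Gruyter, 2010.

\end{thebibliography}

\end{document}
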